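# Positive solutions of the supercritical Lane–Emden equation in a half-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Liouville theorem for the Lane–Emden equation in a half-space fails above the Sobolev exponent. For every $N\ge5$ and every $p$ slightly larger than $\frac{N+2}{N-2}$, the equation $-\Delta u=u^p$ has a positive classical solution in $\mathbb R^N_+$ that vanishes on the boundary. The same holds for the Dirichlet problem for $(-\Delta)^m$ when $N\ge 2m+3$ and $p$ is slightly larger than $\frac{N+2m}{N-2m}$. In these dimensions the half-space theorems of Gidas–Spruck and Reichel–Weth are therefore sharp.

## 1. Introduction

Let $\mathbb R^N_+=\{x_N>0\}$, $N>2m$, and $p_*=\frac{N+2m}{N-2m}$. The problem

$$(-\Delta)^m u=u^p,\quad u>0\quad\text{in }\mathbb R^N_+,\qquad u=\partial_Nu=\dots=\partial_N^{m-1}u=0\quad\text{on }\partial\mathbb R^N_+\tag{1.1}$$

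is the boundary limit problem in the blow-up method for a priori bounds.

**Known results.** There is no classical solution for $1<p\le p_*$. This is due to Gidas and Spruck [GS] for $m=1$, and to Reichel and Weth for all $m$. The latter treated bounded solutions in [RW1] and removed the boundedness assumption in [RW2, Theorem 5].

For $m=1$, nonexistence has been extended to $p>p_*$ in larger and larger classes of solutions. Bounded solutions were excluded by Dancer [Da] and Farina [Fa] in ranges of $p$, and by Chen, Lin and Zou [CLZ] for all $p>1$. Dupaigne, Sirakov and Souplet [DSS] excluded solutions that are monotone in $x_N$, and hence solutions bounded on every finite strip. Dupaigne, Farina and Petitt [DFP] excluded solutions that are stable outside a compact set. The last two results were recently extended to the Lane–Emden system [LS, CHZ].

Whether nonexistence holds for $p>p_*$ with no extra assumption has remained open. For $m=1$ this is equivalent, by [DSS], to asking whether every positive solution is monotone in $x_N$; see [LS, §1.1]. We show that the answer is no.

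**Theorem 1.1.** *Let $m\ge1$ and $N\ge2m+3$. There is $\varepsilon=\varepsilon(m,N)>0$ such that, for every $p\in(p_*,p_*+\varepsilon)$, problem (1.1) has a solution $u\in C^{2m}(\overline{\mathbb R^N_+})$.*

*The solution is bounded on $\{x_N\le1\}$ and unbounded on $\{x_N\le h\}$ for every $h>1$. It tends to $0$ along every vertical ray.*

*The same statement holds with the Navier conditions $u=\Delta u=\dots=\Delta^{m-1}u=0$.*

In particular:

1. In these dimensions, the range $p\le p_*$ in [GS] and [RW2] cannot be enlarged to a longer interval.
2. The extra hypotheses in [CLZ, DSS, DFP] cannot be dropped. Taking both components equal to $u$ shows the same for [LS, CHZ].
3. For $N\ge5$, a positive solution of $-\Delta u=f(u)$ in a half-space with zero boundary values need not be monotone, even if $f\ge0$ is $C^1$ and convex with $f(0)=0$.
4. Adding dummy variables, (1.1) is solvable for $p$ slightly above $\frac{n+2m}{n-2m}$ whenever $2m+3\le n\le N$.

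We do not settle the other supercritical exponents, or the dimensions $N=2m+1,2m+2$.

**The construction.** When $p$ is slightly supercritical, an infinite row of Sobolev bubbles can be in equilibrium. Such a chain behaves like a string under tension, and chains of smaller bubbles are tighter and lighter. Two chains attract each other, while the boundary repels each chain.

We hold a chain down by passing a much tighter chain just beneath it, at a right angle. This bends the first chain into a V whose arms rise to infinity. The second chain is held down by a third, and so on. The crossing points go to infinity, and their heights decrease to $1$. The repulsion of the boundary is thus transmitted to infinity.

Section 3 constructs one chain in a weak external field. Conservation of force and torque locates it up to a bounded error along its whole length. Section 4 arranges the chains, and Section 5 couples them by a fixed point argument.

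The balance between supercriticality and bubble interaction comes from del Pino, Felmer and Musso [DFM]. Infinite arrays of bubbles appear in [LWX], chains of bumps in [Ma], and force and torque balancing in the theory of constant mean curvature surfaces [Ka, KKS].

## 2. Tools

Put $\nu=N-2m\ge3$, $\Gamma(x)=|x|^{-\nu}$, $\langle x\rangle=1+|x|$ and $\kappa=1/3$. Since $p_*-1=4m/\nu$,

$$p_*-1\le 2m-2\kappa,\qquad (\nu-1)p_*\ge N-1+2\kappa.\tag{2.1}$$

We write $x=(x_1,x_\perp)$. A *slab* is a set $\{a<x_1<b\}$. An order of differentiation $j$ always belongs to $\{0,1\}$.

### The Green function

Boggio's formula (see [GGS, RW1]) gives the Green function of (1.1), up to a positive factor:

$$G(x,y)=\Gamma(x-y)\,\frac{I(4x_Ny_N/|x-y|^2)}{I(\infty)},\qquad I(s)=\int_0^s\frac{t^{m-1}\,dt}{(1+t)^{N/2}}.$$

Set $G(x,y)=0$ for $y_N\le0$, and let $H(x,y)=\Gamma(x-y)-G(x,y)$. Let $y^*$ be the reflection of $y$ in the boundary. For $y_N>0$, the substitution $a=1/(1+t)$ shows that $H$ equals $|x-y^*|^{-\nu}$ times a polynomial in $|x-y|^2/|x-y^*|^2$. Hence

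$$0\le G(x,y)\le\Gamma(x-y),\qquad |\nabla_x^jH(x,y)|\le C(x_N+|x-y|)^{-\nu-j}\tag{2.2}$$

for $x\in\mathbb R^N_+$ and $y\in\mathbb R^N$. The Navier Green function $\Gamma(x-y)-\Gamma(x-y^*)$ also satisfies (2.2), so we treat both cases together. We write $GF$ and $HF$ for the integral operators, and we shall solve $u=G(u^p)$.

### Potentials of one-dimensional distributions of mass

**Lemma 2.1.** *(a) Suppose that $F\ge0$ has mass at most $as$ in $B(x,s)$ for all $s\ge h$. Then*

$$\int_{|y-x|\ge h}|x-y|^{-\nu-j}F(y)\,dy\le Cah^{1-\nu-j}.$$

*If also $F\le ah^{1-N}$ on $B(x,h)$, the same bound holds for the integral over $\mathbb R^N$.*

*(b) Let $z:\mathbb R\to\mathbb R^{N-1}$ and $r:\mathbb R\to[1,\infty)$ be $1$-Lipschitz. Put $\rho(x)=|x_\perp-z(x_1)|$, $r=r(x_1)$, and $E_r=r^\kappa(r+\rho)^{1-N-\kappa}$. Then, for $h\ge0$,*

$$\int(h+|x-y|)^{-\nu-j}E_r(y)\,dy\le C\big(h+r(x_1)+\rho(x)\big)^{1-\nu-j}.$$

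*Proof.* For (a), sum over dyadic annuli and use $\nu+1<N$.

For (b), the integral of $E_r$ over a hyperplane $\{x_1=t\}$ is a finite constant. So (a) gives the bound $Ch^{1-\nu-j}$. Also $r+\rho$ is $3$-Lipschitz and $E_r\le(r+\rho)^{1-N}$. Thus (a), with radius $(r+\rho)(x)/6$, gives the bound $C(r+\rho)^{1-\nu-j}$. ∎

### One bubble

Let $U=c(1+|x|^2)^{-\nu/2}$, with $c>0$ chosen so that $U=\Gamma*U^{p_*}$. Put $\mathcal D_0=\frac\nu2+x\cdot\nabla$ and $\mathcal D_a=\partial_a$ for $1\le a\le N$.

**Lemma 2.2.** *There are $Y_0,\dots,Y_N\in C_c^\infty(B(0,1))$ with $\int U^{p_*}\mathcal D_aY_b=\delta_{ab}$, and a linear map $g\mapsto(\phi,c_0,\dots,c_N)$, such that*

$$\phi=\Gamma*(p_*U^{p_*-1}\phi+g)+\sum_bc_bY_b,\qquad \|\phi/U\|_\infty+\sum_b|c_b|\le C\|\langle x\rangle^{N+\kappa}g\|_\infty .$$

*If a sequence of sources $g$ is bounded in this norm and converges weak-$*$, then the functions $\phi/U$ converge uniformly.*

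*Proof.* Let $\mathcal K\phi=\Gamma*(p_*U^{p_*-1}\phi)$. Regard $\phi/U$ as a function on $S^N$ by stereographic projection. Then $\mathcal K$ becomes a multiple of the integral operator with kernel $|\omega-\omega'|^{-\nu}$. It is compact on $L^\infty(S^N)$, and it takes weak-$*$ convergent sequences to uniformly convergent ones.

By the Funk–Hecke formula (see [FL]), its eigenvalue on spherical harmonics of degree $k$ is

$$p_*\prod_{i=0}^{k-1}\frac{i+\nu/2}{i+N-\nu/2}.$$

This equals $1$ exactly when $k=1$. So the kernel of $1-\mathcal K$ is spanned by the $N+1$ functions $\mathcal D_aU$. Its range consists of the functions $h=O(U)$ with $\int U^{p_*-1}(\mathcal D_aU)h=0$ for all $a$.

Integration by parts gives $\int U^{p_*}\mathcal D_aY=-p_*\int U^{p_*-1}(\mathcal D_aU)Y$. By linear independence we can therefore choose the $Y_b$ as stated, and they span a complement of the range. Finally,

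$$\Gamma*\langle x\rangle^{-N-\kappa}\le CU,\qquad \Gamma*\big(\langle x\rangle^{-N-\kappa}1_{\{|x|>R\}}\big)\le CR^{-\kappa/2}U.$$

The first estimate gives the bound. The second reduces the continuity statement to sources supported in a fixed ball, where it follows from the property of $\mathcal K$ above. ∎

### A fixed point principle

A *convex compactum* will mean a nonempty, compact, metrizable, convex subset of a Hausdorff locally convex space.

**Lemma 2.3.** *Let $X,P$ be convex compacta and let $\mathcal F:X\times P\to X$ be continuous. Put $\mathcal Z=\{(\omega,\psi):\mathcal F(\omega,\psi)=\omega\}$. If $\mathcal E:\mathcal Z\to P$ is continuous, then $\mathcal E(\omega,\psi)=\psi$ for some $(\omega,\psi)\in\mathcal Z$.*

*Proof.* The set $\mathcal Z$ is closed. By Dugundji's extension theorem [Du], $\mathcal E$ extends to a continuous map $X\times P\to P$. Apply the Schauder–Tychonoff theorem to $(\mathcal F,\mathcal E)$. ∎

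## 3. One chain in a weak external field

Call $r:\mathbb R\to[1,\infty)$ *admissible* if it is $1$-Lipschitz and $\int r^{1-\nu}\le1$. Given $\tau>0$, let $P(r)$ be the set of Lipschitz functions $\psi$ on $\mathbb R^N$ with

$$|\nabla^j\psi(x)|\le\tau\, r(x_1)^{1-\nu-j}\quad\text{a.e.},\qquad j=0,1.$$

With locally uniform convergence, this is a convex compactum.

Given a $1$-Lipschitz $z$, define $\rho$ as in Lemma 2.1 and put $\Theta=\min\{1,(2-\rho/r)_+\}$. Then $\Theta=1$ for $\rho\le r$, $\Theta=0$ for $\rho\ge2r$, and $|\nabla\Theta|\le4/r$.

**Proposition 3.1.** *For every $p>p_*$ sufficiently close to $p_*$, there are positive constants $\tau,\sigma,T,C_0$ and a convex compactum $X$ with the following property.*

*For each admissible $r$ and each $\theta\in[0,\tau]$ there is a continuous map $\mathcal F:X\times P(r)\to X$. Each pair $(\omega,\psi)$ with $\mathcal F(\omega,\psi)=\omega$ determines a $1$-Lipschitz function $z$ with $z(0)=0$ and a continuous function $f>0$ on $\mathbb R^N$. They depend continuously on $(\omega,\psi)$ for locally uniform convergence, and they satisfy:*

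*(i) $f^{1/p}=\Gamma*f+\Theta\psi$, $\ f\le C_0(1+\rho)^{1-N-2\kappa}$, and $f(0)\ge1/C_0$.*

*(ii) The mass of $f$ in any slab of width $l\ge C_0$ lies between $0.99\,\sigma l$ and $1.01\,\sigma l$.*

*(iii) The vector*

$$\Phi(t)=T(e_1-\theta e_N)-\int_0^t\!\!\int_{\{x_1=s\}}f\,\nabla(\Theta\psi)\,dx_\perp\,ds\tag{3.1}$$

*satisfies $\Phi_1\ge T/2$, and*

$$\Big|z(t)-\int_0^t\frac{\Phi_\perp(s)}{\Phi_1(s)}\,ds\Big|\le C_0\qquad\text{for all }t\in\mathbb R.$$

Thus $\sigma$ is the mass per unit length of the chain, and $T$ is its tension.

*Proof.* Put $M=\int U^{p_*}$ and $Z=\sum_{n\ge1}n^{-\nu}$. Define $\ell>0$ by

$$\Big(\frac\nu2-\frac N{p+1}\Big)\int U^{p_*+1}=\nu M^2Z\,\ell^{-\nu}.\tag{3.2}$$

This is possible precisely because $p>p_*$, and $\ell\to\infty$ as $p\downarrow p_*$. Set

$$\sigma=M/\ell,\qquad T=\nu M^2Z\,\ell^{-\nu-1},\qquad\tau=\ell^{-\nu-2}.$$

We first fix a small $\eta\in(0,1/10)$ and then take $p$ close to $p_*$. In Steps 1–5, constants depend only on $m,N$. The symbol $o(1)$ refers to $p\downarrow p_*$ with $\eta$ fixed, uniformly in all other data. We write $\mathsf e$ for any quantity of the form $O(\eta^2)+o(1)$.

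**Step 1. The ansatz.** Let $X$ consist of the triples $\omega=(s,\zeta,g)$, where $s_i\in\mathbb R$ and $\zeta_i\in\mathbb R^N$ for $i\in\mathbb Z$, $g\in L^\infty(\mathbb R^N)$, and

$$|s_i|\le\eta,\qquad|\zeta_i|\le\eta,\qquad|g|\le\eta^2.$$

We use the product topology for $(s,\zeta)$ and the weak-$*$ topology for $g$.

Define $\xi_0=0$ and $\xi_{i+1}-\xi_i=\ell(e_1+\zeta_i)$. The polygon through these points is the graph $\xi(t)=(t,z(t))$ of a $1$-Lipschitz function $z$. With $\mu_i=e^{2s_i/\nu}$, put

$$U_i=\mu_i^{-\nu/2}U\Big(\frac{x-\xi_i}{\mu_i}\Big),\qquad w_i=\langle x-\xi_i\rangle^{-N-\kappa},\qquad W=\sum_iU_i,\qquad w=\sum_iw_i.$$

Define $Y_{ib}$ from $Y_b$ by the same rescaling. Lemma 2.2, rescaled, gives

$$\phi_i=\Gamma*(p_*U_i^{p_*-1}\phi_i+gw_i)+\Upsilon_i,\qquad\Upsilon_i=\sum_bc_{ib}Y_{ib},\qquad|\phi_i|\le C\eta^2U_i.\tag{3.3}$$

Set

$$V=\sum_i(U_i+\phi_i)+\Theta\psi,\qquad f=V^p,$$

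and define $\Phi$ by (3.1). We check next that $V>0$.

Let $d(x)=\min_i\langle x-\xi_i\rangle$, so that $1+\rho/2\le d\le1+\rho+\ell$. If the minimum is attained at $i_0$, then $\langle x-\xi_i\rangle\asymp d+\ell|i-i_0|$. Therefore

$$W\asymp d^{-\nu}(1+d/\ell),\qquad w\asymp d^{-N-\kappa}(1+d/\ell).$$

On the support of $\Theta$ we have $d\le4\ell r$, so $W\ge c\ell^{-\nu}r^{1-\nu}$ and $|\Theta\psi|\le C\ell^{-2}W$. Thus $V=(1+\mathsf e)W>0$. Since $W$ is bounded, (2.1) gives

$$f\le CW^{p_*}\le Cd^{-N-2\kappa}(1+d/\ell)\le Cd^{-\kappa}w.\tag{3.4}$$

The two inequalities in (i) follow.

**Step 2. The remainder and the masses.** Define

$$g^\sharp=\frac1w\Big(f-\sum_iU_i^{p_*}-p_*\sum_iU_i^{p_*-1}\phi_i\Big).$$

By (3.4), $|g^\sharp|\le Cd^{-\kappa}$. This is at most $\eta^2$ where $d\ge R(\eta)$. Where $\langle x-\xi_i\rangle\le R(\eta)$ we have $V=U_i+\phi_i+o(1)$, and Taylor's formula gives $|g^\sharp|\le C\eta^4+o(1)$. Hence

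$$|g^\sharp|\le\eta^2\quad\text{on }\mathbb R^N.\tag{3.5}$$

Let $B_i=B(\xi_i,\ell/4)$, and call $B_i'=B(\xi_i,\sqrt\ell)$ the $i$-th *core*. On $B_i$ we have $f\le Cw_i$. Dominated convergence and (3.4) give

$$\int_{B_i'}f=Me^{s_i}+\mathsf e,\qquad\int_{B_i}V^{p+1}=\int U^{p_*+1}+\mathsf e,\qquad f\le C\ell^{-\kappa/2}w\ \text{ off the cores}.\tag{3.6}$$

The integral of $w_i$ over $\{x_1=t\}$ is at most $C\langle t-\xi_{i,1}\rangle^{-1-\kappa}$. So $w$ has integral at most $C$ over each such hyperplane, and mass at most $Cl/\ell$ in each slab of width $l\ge\ell/10$. Also $w\le C\ell^{-N}$ where $d\ge\ell/10$.

Let $t_i=(\xi_{i,1}+\xi_{i+1,1})/2$. The slab $\{t_{i-1}<x_1<t_i\}$ contains $B_i$. It has width $\ell(1+O(\eta))$ and $f$-mass $M(1+O(\eta))+o(1)$. This proves (ii).

Write $\mathcal D^i=\frac\nu2+(x-\xi_i)\cdot\nabla$. The choice of $\tau$ and the admissibility of $r$ give

$$\Phi(t)=T(e_1+o(1)),\qquad\int_{B_i}f\,\mathcal D^i(\Theta\psi)=o(\ell^{-\nu}).\tag{3.7}$$

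**Step 3. Two balancing quantities.** Put $h_i=\Gamma*(f1_{\mathbb R^N\setminus B_i})$ and define

$$S_i=\Big(\frac\nu2-\frac N{p+1}\Big)\int_{B_i}V^{p+1}+\frac{\ell}{4(p+1)}\int_{\partial B_i}V^{p+1}-\int_{B_i}f\,\mathcal D^ih_i,$$

$$\Pi(t)=\iint_{x_1<t<y_1}\nabla\Gamma(x-y)f(x)f(y)\,dx\,dy-\frac{e_1}{p+1}\int_{\{x_1=t\}}V^{p+1}.$$

With $\hat\xi_i=\xi_i/\ell$, let

$$\mathcal A_i=\sum_{k\ne i}\frac{e^{s_i+s_k}}{|\hat\xi_k-\hat\xi_i|^{\nu}},\qquad \mathcal B_i=\sum_{k\le i<l}e^{s_k+s_l}\frac{\hat\xi_l-\hat\xi_k}{|\hat\xi_l-\hat\xi_k|^{\nu+2}}.$$

We claim that

$$S_i=\tfrac\nu2M^2\ell^{-\nu}(2Z-\mathcal A_i+\mathsf e),\qquad\Pi(t_i)=\nu M^2\ell^{-\nu-1}(\mathcal B_i+\mathsf e).\tag{3.8}$$

Apply Lemma 2.1(a) to $w1_{\mathbb R^N\setminus B_i}$, with $a=C/\ell$ and $h=\ell/10$. It gives $|\nabla^jh_i|\le C\ell^{-\nu-j}$ on $B_i$. Together with (3.6), it also gives

$$h_i(\xi_i)=M\ell^{-\nu}\Big(\sum_{k\ne i}e^{s_k}|\hat\xi_k-\hat\xi_i|^{-\nu}+\mathsf e\Big).$$

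Since $\int_{B_i}f\,|x-\xi_i|=o(\ell)$, we obtain $\int_{B_i}f\,\mathcal D^ih_i=\frac\nu2M^2\ell^{-\nu}(\mathcal A_i+\mathsf e)$. The boundary term in $S_i$ is $O(\ell^{-N})$. Now (3.2) proves the first formula.

For $x_1<t_i$, Lemma 2.1(a) with $h=\max\{t_i-x_1,\ell/10\}$ gives

$$\int_{y_1>t_i}|x-y|^{-\nu-1}w(y)\,dy\le C\ell^{-1}(\ell+t_i-x_1)^{-\nu}.$$

The integral of the right side against $w(x)$ over $\{x_1<t_i\}$ is at most $C\ell^{-\nu-1}$. By (3.6), pairs $(x,y)$ with a point off the cores therefore contribute $o(\ell^{-\nu-1})$ to $\Pi(t_i)$. On a pair of cores, the kernel equals its value at the centres up to relative error $O(\ell^{-1/2})$. Finally, $V\le C\ell^{-1}(\ell+\rho)^{1-\nu}$ on $\{x_1=t_i\}$, so the hyperplane term is $O(\ell^{-N-1})$. This proves (3.8).

**Step 4. The map $\mathcal F$.** Define

$$\mathcal R_i=\Big(-\frac{2\ell^\nu}{\nu M^2}\Big[S_i-\int_{B_i}f\,\mathcal D^i(\Theta\psi)\Big],\ \ \frac{\ell^{\nu+1}}{\nu M^2}\big[\Pi(t_i)-\Phi(t_i)\big]\Big).$$

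At $(s,\zeta)=0$ we have $(\mathcal A_i,\mathcal B_i)=(2Z,Ze_1)$. Moreover, $(\hat\xi_l-\hat\xi_k)/(l-k)$ is $e_1$ plus the average of $\zeta_k,\dots,\zeta_{l-1}$. Hence (3.7), (3.8) and Taylor's formula give

$$\mathcal R=\mathcal L(s,\zeta)+\mathsf e\quad\text{in }l^\infty(\mathbb Z;\mathbb R^{N+1}).\tag{3.9}$$

Here $\mathcal L$ is the linearization of $(\mathcal A,\mathcal B)$ at $0$. It is a convolution operator with summable kernel.

To compute its symbol, take $s_k=\hat s\,e^{\mathrm ik\vartheta}$ and $\zeta_k=\hat\zeta\, e^{\mathrm i(k+1/2)\vartheta}$, with $|\vartheta|\le\pi$. Define $\mathbf u,\mathbf v\in l^2$ by

$$\mathbf u_n=2n^{-\nu/2}\cos\frac{n\vartheta}2,\qquad\mathbf v_n=n^{-\nu/2-1}\,\frac{\sin(n\vartheta/2)}{\sin(\vartheta/2)},\qquad n\ge1,$$

using the limiting value at $\vartheta=0$. Group the terms by the difference $n$ of the two indices. The variations of $\mathcal A_k$ and $\mathcal B_k$ are

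$$\begin{aligned}
e^{-\mathrm ik\vartheta}\,\delta\mathcal A_k&=|\mathbf u|^2\hat s-\nu(\mathbf u\cdot\mathbf v)\hat\zeta_1,\\
e^{-\mathrm i(k+1/2)\vartheta}\,\delta\mathcal B_{k,1}&=(\mathbf u\cdot\mathbf v)\hat s-(\nu+1)|\mathbf v|^2\hat\zeta_1,\\
e^{-\mathrm i(k+1/2)\vartheta}\,\delta\mathcal B_{k,\perp}&=|\mathbf v|^2\hat\zeta_\perp .
\end{aligned}$$

We have $\mathbf v_1=1$, and $\mathbf u_1,\mathbf u_2$ never vanish together. By the Cauchy–Schwarz inequality, the $2\times2$ block has determinant at most $-|\mathbf u|^2|\mathbf v|^2<0$. So the symbol is invertible everywhere. By Wiener's lemma, $\mathcal L$ has an inverse with summable kernel, which depends only on $m,N$.

Define

$$\mathcal F(\omega,\psi)=\big((s,\zeta)-\mathcal L^{-1}\mathcal R,\ g^\sharp\big).$$

By (3.5) and (3.9), $\mathcal F$ takes values in $X$.

We check continuity along a convergent sequence in $X\times P(r)$. By Lemma 2.2, the functions $z,V,f,g^\sharp$ and $\Theta\psi$ converge locally uniformly, and $\nabla(\Theta\psi)$ converges weak-$*$. Lemma 2.1(b) gives

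$$\int_{y_1>t}|x-y|^{-\nu-1}f(y)\,dy\le C\langle x-\xi(t)\rangle^{-\nu}\qquad(x_1<t),\tag{3.10}$$

and the same holds with the two sides exchanged. Together with (3.4), this makes the tails of all integrals in $\mathcal R_i$ uniformly small. So each $\mathcal R_i$ converges. Since the kernel of $\mathcal L^{-1}$ is summable, $\mathcal F$ is continuous.

**Step 5. Fixed points solve the equation.** Suppose $\mathcal F(\omega,\psi)=\omega$. Then $g=g^\sharp$ and $\mathcal R=0$. Summing (3.3) gives

$$V=\Gamma*f+\Psi,\qquad\Psi=\Theta\psi+\sum_i\Upsilon_i .$$

In particular, $V$ is locally Lipschitz.

Integrate $f\nabla V=\nabla(V^{p+1})/(p+1)$ over a slab. Pairs of points inside the slab cancel because $\nabla\Gamma$ is odd. We obtain

$$\Pi(b)-\Pi(a)=-\int_{\{a<x_1<b\}}f\,\nabla\Psi.\tag{3.11}$$

Next integrate $f\,\mathcal D^iV$ over $B_i$. After symmetrization, pairs inside $B_i$ cancel because $\nu\Gamma(x)+x\cdot\nabla\Gamma(x)=0$. We obtain $S_i=\int_{B_i}f\,\mathcal D^i\Psi$.

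Combine these identities with $\mathcal R=0$, using (3.11) with $(a,b)=(t_{i-1},t_i)$. This gives

$$\int f\,\nabla\Upsilon_i=0,\qquad\int f\,\mathcal D^i\Upsilon_i=0.$$

By the choice of the $Y_b$, this is a linear system for $(c_{ib})_b$ with matrix $\delta_{ab}+O(\eta)+o(1)$. Hence every $\Upsilon_i$ vanishes, which proves (i). By (3.11), we now have $\Pi(t)=\Phi(t)$ for all $t$.

**Step 6. Conservation of torque.** Constants may now depend on $p$. Write $x\wedge v=x_1v_\perp-v_1x_\perp$, and put

$$\Omega(t)=\iint_{x_1<t<y_1}x\wedge\nabla\Gamma(x-y)\,f(x)f(y)\,dx\,dy-\frac1{p+1}\int_{\{x_1=t\}}(x\wedge e_1)V^{p+1}.$$

The kernel $x\wedge\nabla\Gamma(x-y)$ is antisymmetric in $(x,y)$, and rotation fields are divergence free. The proof of (3.11) therefore gives

$$\Omega(t)-\Omega(0)=-\int_0^t\!\!\int_{\{x_1=s\}}f\;x\wedge\nabla(\Theta\psi)\,dx_\perp\,ds=\int_0^t\xi(s)\wedge\Phi'(s)\,ds+O(1).$$

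The error is at most $C\int r^{1-\nu}$, because $\rho\le2r$ on the support of $\Theta$.

On the other hand, (3.10) gives

$$|\Omega(t)-\xi(t)\wedge\Pi(t)|\le C\int f(x)\langle x-\xi(t)\rangle^{1-\nu}dx+C\int_{\{x_1=t\}}\rho\,V^{p+1}\le C,$$

where we used $\nu>2$. Since $\Pi=\Phi$, integration by parts shows that

$$J(t)=\int_0^t\xi'\wedge\Phi=\int_0^t(\Phi_\perp-\Phi_1z')$$

is bounded. By (3.7), $\Phi_1\ge T/2$. Also $\int|\Phi'|\le C$. Hence

$$\int_0^t\frac{\Phi_\perp}{\Phi_1}-z(t)=\int_0^t\frac{J'}{\Phi_1}=\frac{J(t)}{\Phi_1(t)}+\int_0^t\frac{J\,\Phi_1'}{\Phi_1^2}=O(1).$$

This proves (iii). ∎

## 4. Arranging infinitely many chains

### Parameters

Fix $p$ as in Proposition 3.1, so close to $p_*$ that $\alpha=\frac{2m}{p-1}$ lies in $(\frac\nu2-\frac1{20},\frac\nu2)$. Put $\lambda=\nu-1-\alpha$ and $\gamma=2.1/\nu$. Since $\nu\ge3$,

$$\lambda>\tfrac12,\qquad\gamma<1,\qquad1<\gamma(\nu-1)\le\alpha-\tfrac1{20}.\tag{4.1}$$

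Set

$$\theta_n=100^{-n},\qquad K=100^{60\nu},\qquad L_n=K^n=\theta_n^{-60\nu},$$

and define $D_n$ by

$$\pi\sigma^2K^{-\lambda}D_n^{1-\nu}=T\theta_n .$$

Then $D_n\to\infty$ geometrically, $\theta_nD_n\to0$, and $D_n/L_n=o(\theta_n)$.

We shall choose three large constants, in the order $\Lambda$, $A$, $n_0$. Chains are indexed by $n\ge n_0$. From now on:

- $C_*$ depends only on $m,N,p$;
- $C$ and the constants in $O(\cdot)$ may also depend on $\Lambda$;
- $o(1)$ refers to $n\to\infty$ with $\Lambda,A$ fixed, uniformly over all chains.

We omit the index $n$ when it is clear. Put

$$R_n=D_n/\Lambda,\qquad r_n(t)=R_n^{1-\gamma}\big(R_n+\big||t|-L_n\big|\big)^\gamma .$$

By (4.1), $\int r_n^{1-\nu}\le CR_n^{2-\nu}$. So $r_n$ is admissible and $\theta_n\le\tau$ for large $n$. Moreover, for both signs and all $h\ge0$,

$$\Lambda^{1-\gamma}r(t)\le D+|t\mp L|,\qquad\int_{||t|-L|\ge h}r^{-\nu}dt\le C\theta\,(1+h/D)^{-1.1}.\tag{4.2}$$

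### Frames

Denote the original coordinates by $\bar x$. Let $O_n$ be the identity for even $n$, and the map exchanging the first two coordinates for odd $n$. *Frame $n$* has coordinates $x$ given by

$$\bar x=b_n+L_n^{-1}O_nx,\qquad b_n=n(e_1+e_2)+\Big(1+\sum_{k\ge n}\big(\theta_k+\theta_{k+1}+D_k/L_k\big)\Big)e_N.$$

In frame $n$, a potential $v$ is represented by $L_n^{-\alpha}v(\bar x)$, and a density $F$ by $L_n^{-\alpha p}F(\bar x)$. Since $\alpha p=\alpha+2m$, the relations $v=\Gamma*F$ and $F=v^p$ do not depend on the frame. A line density equal to $1$ in frame $k$ equals $L_k^{-\lambda}$ in the original coordinates, and $K^{(n-k)\lambda}$ in frame $n$.

In frame $n$, put

$$a_n^\pm=\pm L_n(e_1-\theta_ne_N),\qquad D^+=D_n,\qquad D^-=KD_{n-1}\in[D_n,KD_n].$$

The points $b_n$ were chosen so that the point $a_{n\pm1}^\mp$ of frame $n\pm1$ has coordinates $a_n^\pm\mp D^\pm e_N$ in frame $n$. Thus chain $n+1$ will pass below $a_n^+$, and chain $n-1$ above $a_n^-$.

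### The allowed external fields

The vertical attractions exerted by these two neighbours are modelled by

$$\beta^\pm(t)=\sigma K^{\mp\lambda}\int_{\mathbb R}\frac{\nu D^\pm\,ds}{\big((t\mp L)^2+s^2+(D^\pm)^2\big)^{\nu/2+1}}.$$

In polar coordinates, $\int\beta^\pm=2\pi\sigma K^{\mp\lambda}(D^\pm)^{1-\nu}$. Hence

$$\sigma\int\beta^+=2T\theta,\qquad\sigma\int\beta^-=200K^{\nu-1-2\alpha}\,T\theta\le T\theta/100.\tag{4.3}$$

Define the boxes

$$\mathcal C^\pm=\{|x_1\mp L|<AD,\ |x_\perp-a^\pm_\perp|<\sqrt D\}.$$

Let $P_n$ consist of the functions $\psi\in P(r_n)$ such that, almost everywhere,

$$|\partial_N\psi+\beta^+(x_1)|\le\tfrac1{10}\beta^+(x_1)\ \text{ on }\mathcal C^+,\qquad|\partial_N\psi|\le2\beta^-(x_1)\ \text{ on }\mathcal C^-.\tag{4.4}$$

This set is convex and compact. To see that it is nonempty, let $\psi$ be $-\beta^+(x_1)$ times the truncation of $x_N-a_N^+$ to $[-\sqrt D,\sqrt D]$. This function satisfies (4.4) for large $n$, and $|\nabla^j\psi|\le C_*(D+|x_1-L|)^{1-\nu-j}$. By (4.2), it lies in $P_n$ when $\Lambda$ is large.

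Let $\mathcal F_n$ be the map of Proposition 3.1 for $r_n$ and $\theta_n$. A *chain of index $n$* is a pair $(z_n,f_n)$ coming from a solution of $\mathcal F_n(\omega,\psi)=\omega$ with $\psi\in P_n$. We place it in frame $n$. We write $\Sigma_n$ for the graph of $z_n$, and $\rho_n,\Theta_n$ for the associated functions.

**Lemma 4.1 (shape).** *If $A$ and then $n_0$ are large, every chain of index $n\ge n_0$ satisfies*

$$|z_n(t)+\theta te_N|\le C+C\theta(|t|-L)_+,\tag{4.5}$$

$$\theta_{n+1}\langle\bar x-b_n\rangle\le\bar x_N-1\le3\theta_n\langle\bar x-b_n\rangle\qquad\text{for }\bar x\in\Sigma_n.\tag{4.6}$$

*Proof.* We have $|\Phi'|\le Cr^{-\nu}$. By (4.2), $\Phi(t)-\Phi(0)=O(\theta)$ for all $t$, and

$$|\Phi(t)-\Phi(0)|\le C\theta\big(1+(L-|t|)/D\big)^{-1.1}\qquad\text{for }|t|\le L.$$

The integral of the last bound is $O(\theta D)=o(1)$. So (4.5) follows from Proposition 3.1(iii).

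By (4.5), within the slab $\{|x_1\mp L|<AD\}$, the box $\mathcal C^\pm$ contains $\{\rho<\sqrt D/2\}$ and is contained in $\{\rho<2\sqrt D\}$. Hence $\Theta=1$ on the box, and the rest of the slab has $f$-mass $o(D)$. By (4.2) and $r^{-\nu}\le C\theta/D$,

$$\int_{\mathbb R^N\setminus(\mathcal C^+\cup\,\mathcal C^-)}f\,|\nabla(\Theta\psi)|\le C\theta/A+o(\theta)\le T\theta/10$$

when $A$ and $n_0$ are large.

The functions $\beta^\pm$ vary by a factor $1+o(1)$ on intervals of length $2C_0$. For large $A$, the interval $|t-L|<AD$ carries at least $99\%$ of $\int\beta^+$. So Proposition 3.1(ii), (4.3) and (4.4) give

$$1.7\,T\theta\le-\int_{\mathcal C^+}f\,\partial_N\psi\le2.3\,T\theta,\qquad\Big|\int_{\mathcal C^-}f\,\partial_N\psi\Big|\le T\theta/10.$$

Recall that $\Phi_N(0)=-T\theta$ and $\Phi_1=T+o(1)$. Then (3.1) yields

$$\tfrac12\theta\le\pm\frac{\Phi_N(t)}{\Phi_1(t)}\le\tfrac32\theta\qquad\text{for }\pm t\ge L+AD.$$

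Put $\bar t=t/L$. The height of $b_n$ is $1+(\frac{101}{99}+o(1))\theta$, and $\theta AD=o(1)$. By Proposition 3.1(iii), on $\Sigma_n$ we have

$$\frac{\bar x_N-1}{\theta}=\begin{cases}\frac{101}{99}-\bar t+o(1),&|\bar t|\le1,\\[2pt] \frac{101}{99}\mp1+k(\bar t)(|\bar t|-1)+o(1),&\pm\bar t\ge1,\end{cases}$$

with $\frac12\le k(\bar t)\le\frac32$. Also $\langle\bar x-b_n\rangle=(1+o(1))(1+|\bar t|)$ by (4.5). Since $\frac2{99}>\frac2{100}$, this proves (4.6). ∎

**Lemma 4.2 (separation).** *Take one chain of each index $n\ge n_0$. Work in frame $n$, and let $x\in\Sigma_n$ and $t=x_1$.*

*(a) $\operatorname{dist}(x,\Sigma_{n\pm1})\ge\frac12(D+|t\mp L|)\ge\frac12\Lambda^{1-\gamma}r(t)$.*

*(b) The distances from $x$ to $\partial\mathbb R^N_+$ and to each $\Sigma_k$ with $|k-n|\ge2$ are at least $h(t)=\theta(L+|t|)/200$. Moreover,*

$$L^\lambda\big(r(t)/h(t)\big)^{\nu-1}\le\theta^\nu.\tag{4.7}$$

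*Proof.* By (4.5) for the indices $n$ and $n\pm1$, every $y\in\Sigma_{n\pm1}$ satisfies

$$x-y=(x_1\mp L)e_1-y_2e_2\pm D^\pm e_N+O\big(1+\theta|x_1\mp L|+\theta|y_2|\big).\tag{4.8}$$

The error is $o(1)$ times the length of the main term. With (4.2), this proves (a).

For (b), the distance to the boundary is controlled by (4.6). Let $k\ge n+2$, $\bar x\in\Sigma_n$ and $\bar y\in\Sigma_k$. Since $|b_k-b_n|\le2(k-n)$,

$$\langle\bar y-b_k\rangle\le|\bar x-\bar y|+(1+2(k-n))\langle\bar x-b_n\rangle.\tag{4.9}$$

By (4.6),

$$|\bar x-\bar y|\ge\bar x_N-\bar y_N\ge\theta_{n+1}\langle\bar x-b_n\rangle-3\theta_k\langle\bar y-b_k\rangle.$$

Since $\theta_k(1+2(k-n))\le\theta_{n+1}/20$, these inequalities give $|\bar x-\bar y|\ge\frac12\theta_{n+1}\langle\bar x-b_n\rangle$. Inserting this in (4.9) gives also $|\bar x-\bar y|\ge\theta_k\langle\bar y-b_k\rangle$. These two bounds prove the separation for both orders of the indices.

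Finally, $r(t)\le2DL^{\gamma-1}(L+|t|)$, so $r/h\le\theta^{-2}L^{\gamma-1}$ for large $n$. By (4.1),

$$L^\lambda(r/h)^{\nu-1}\le\theta^{-2\nu}L^{\gamma(\nu-1)-\alpha}\le\theta^{-2\nu}L^{-1/20}=\theta^\nu.\qquad∎$$

We require $\Lambda^{1-\gamma}\ge20$. Then all the lower bounds in Lemma 4.2 are at least $10r(t)$. They therefore remain valid, up to a factor $\frac12$, at every point with $\rho_n\le2r_n$. The tubes

$$\mathcal N_n=\{\rho_n<r_n\}$$

are pairwise disjoint and lie in $\mathbb R^N_+$.

The tubes also go to infinity. On $\mathcal N_n$, with $\bar t=x_1/L$, (4.5) and (4.7) give $\bar x=b_n+\bar t\,O_ne_1+o(1+|\bar t|)$. Since $|b_n+\bar t\,O_ne_1|\ge(n+|\bar t|)/3$,

$$|\bar x|\ge n/4\quad\text{on }\mathcal N_n.\tag{4.10}$$

## 5. Proof of Theorem 1.1

We apply Lemma 2.3 to the convex compacta

$$\mathbf X=\prod_{n\ge n_0}X,\qquad\mathbf P=\Big(\prod_{n\ge n_0}P_n\Big)\times\{q\in L^\infty(\mathbb R^N):0\le q\le1\},$$

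and to the map with components $\mathcal F_n(\omega_n,\psi_n)$. The last factor of $\mathbf P$ carries the weak-$*$ topology. A point of the corresponding set $\mathcal Z$ gives one chain of each index, together with a function $q$ of $\bar x$.

For such a point, define densities in frame $n$ by

$$Q_n=(r_n+\rho_n)^{1-N-\kappa},\qquad F_n=1_{\mathcal N_n}f_n+qQ_n.$$

Put $F_{n_0-1}=0$. Transfer these densities to the original coordinates, and set

$$u=\sum_nGF_n,\qquad Q=\sum_nQ_n.$$

Define $\mathcal E=((\psi_n^\sharp)_n,q^\sharp)$ by

$$\psi_n^\sharp=\Theta_n\,(u-\Gamma*f_n)\ \text{ in frame }n,\qquad q^\sharp=\begin{cases}u^p/Q&\text{on }\mathbb R^N_+\setminus\bigcup_n\mathcal N_n,\\0&\text{elsewhere.}\end{cases}$$

We show that $\mathcal E$ is a continuous map from $\mathcal Z$ to $\mathbf P$.

**Step 1. Basic bounds.** In frame $n$, with $E_r$ as in Lemma 2.1(b), Proposition 3.1(i) gives

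$$F_n\le C_*E_1,\qquad|F_n-f_n|\le C_*Q_n\le C_*R_n^{-\kappa}E_{r_n}.\tag{5.1}$$

Hence

$$\Gamma*F_n\le C_*(1+\rho_n)^{1-\nu},\qquad|\nabla^j\Gamma*(F_n-f_n)|=o(r_n^{1-\nu-j}).\tag{5.2}$$

Now apply Lemma 2.1(b) and (2.2) in frame $k$, and pass to frame $n$. This gives

$$\begin{aligned}|\nabla^j\Gamma*F_k|&\le C_*K^{(n-k)\lambda}\operatorname{dist}(x,\Sigma_k)^{1-\nu-j},\\ |\nabla^jHF_k|&\le C_*K^{(n-k)\lambda}\operatorname{dist}(x,\partial\mathbb R^N_+)^{1-\nu-j}.\end{aligned}\tag{5.3}$$

In the original coordinates we have

$$\Gamma*F_n\le C_*L_n^{-\lambda}\operatorname{dist}(\bar x,\Sigma_n)^{1-\nu},\qquad Q_n\le L_n^{-\lambda-\kappa}\operatorname{dist}(\bar x,\Sigma_n)^{1-N-\kappa}.\tag{5.4}$$

Each $\Gamma*F_n$ and each $Q_n$ is bounded. By (4.10) and (5.4), the series $\sum\Gamma*F_n$ and $\sum Q_n$ converge uniformly on bounded sets, uniformly over $\mathcal Z$. In particular, $u$ is bounded on bounded sets.

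**Step 2. $\psi_n^\sharp\in P(r_n)$.** In frame $n$, on $\{\rho_n\le2r_n\}$, write

$$u-\Gamma*f_n=\Gamma*F_{n+1}+\Gamma*F_{n-1}+v_n,$$

where

$$v_n=\Gamma*(F_n-f_n)+\sum_{|k-n|\ge2}\Gamma*F_k-\sum_kHF_k.$$

We have $\sum_kK^{(n-k)\lambda}\le C_*L^\lambda$. By (5.2), (5.3) and Lemma 4.2(b),

$$|\nabla^jv_n|\le o(r^{1-\nu-j})+C_*L^\lambda h^{1-\nu-j}=o(r^{1-\nu-j}).\tag{5.5}$$

By Lemma 4.2(a),

$$|\nabla^j\Gamma*F_{n\pm1}|\le C_*(D+|x_1\mp L|)^{1-\nu-j}\le C_*(\Lambda^{1-\gamma}r)^{1-\nu-j}.\tag{5.6}$$

Since $|\nabla\Theta_n|\le4/r$, we conclude that

$$|\nabla^j\psi_n^\sharp|\le\big(C_*\Lambda^{-(1-\gamma)(\nu-1)}+o(1)\big)\,r^{1-\nu-j}.$$

Fix $\Lambda$ so large that the first coefficient is at most $\tau/2$ and the earlier requirements on $\Lambda$ hold. This choice depends only on $m,N,p$. Then fix $A$ as in Lemma 4.1. For large $n_0$ we get $\psi_n^\sharp\in P(r_n)$.

**Step 3. $\psi_n^\sharp$ satisfies (4.4).** Let $x\in\mathcal C^\pm$. There $\Theta_n=1$, $r\ge D/\Lambda$, and $\beta^\pm\ge c(A)D^{-\nu}$. By (5.5) and (5.6),

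$$\partial_N\psi_n^\sharp=\partial_N\Gamma*F_{n\pm1}+o(D^{-\nu}).$$

For $n=n_0$ and the lower sign, this already gives (4.4). In the other cases we split $F_{n\pm1}$ in its own frame.

The part where $\rho_{n\pm1}>\sqrt D$ is bounded by $CD^{-\kappa/2}E_{\sqrt D}$. By Lemmas 2.1(b) and 4.2(a), it contributes $o(D^{-\nu})$.

For $y$ in the remaining part, (4.8) holds with the error replaced by $O(\sqrt D+\theta|y_2|)$. Therefore

$$\partial_N\Gamma(x-y)=\frac{\mp\nu D^\pm}{\big((x_1\mp L)^2+y_2^2+(D^\pm)^2\big)^{\nu/2+1}}+o\big((D+|y_2|)^{-\nu-1}\big).$$

Divide the $y_2$-axis into intervals of length $KC_0$. By Proposition 3.1(ii) and (5.1), the mass of this part over each interval, divided by the length, is $\sigma K^{\mp\lambda}$ up to relative error $0.01+o(1)$. The main term of the kernel varies by a factor $1+o(1)$ on each interval. Summing over the intervals gives

$$|\partial_N\psi_n^\sharp\pm\beta^\pm|\le(0.01+o(1))\,\beta^\pm\quad\text{on }\mathcal C^\pm.$$

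Thus $\psi_n^\sharp\in P_n$.

**Step 4. $0\le q^\sharp\le1$.** Outside $\mathcal N_n$ we have $1+\rho_n\ge(r_n+\rho_n)/2$. So (5.2) and (2.1) give

$$(\Gamma*F_n)^p\le CR_n^{-\kappa}Q_n\quad\text{outside }\mathcal N_n.$$

This inequality does not depend on the frame. Also $u\le\sum_n\Gamma*F_n\le2\sup_nn^2\,\Gamma*F_n$. Hence, outside all the tubes,

$$u^p\le C\Big(\sup_{n\ge n_0}n^{2p}R_n^{-\kappa}\Big)\,Q\le Q$$

for large $n_0$, because $R_n$ grows geometrically. We now fix $n_0$.

**Step 5. Continuity.** Consider a convergent sequence in $\mathcal Z$. For each $n$, the functions $z_n,f_n,Q_n$ converge locally uniformly. The limiting set $\{\rho_n=r_n\}$ is null, so $1_{\mathcal N_n}$ converges almost everywhere. Hence $F_n$ converges weak-$*$.

By (5.1) and Lemma 2.1(a), the tails of the integrals $GF_n$ and $\Gamma*f_n$ are uniformly small, so these functions converge pointwise. By Step 1, $u$ and $Q$ converge pointwise.

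The functions $\psi_n^\sharp$ are uniformly Lipschitz, so they converge locally uniformly. By (4.10), $q^\sharp$ converges almost everywhere, hence weak-$*$. So $\mathcal E$ is continuous.

**Step 6. The solution.** Lemma 2.3 gives a point of $\mathcal Z$ with $\psi_n=\psi_n^\sharp$ for all $n$ and $q=q^\sharp$.

On $\mathcal N_n$ we have $\Theta_n=1$ and $q=0$. There Proposition 3.1(i) gives

$$\sum_kF_k=f_n=(\Gamma*f_n+\psi_n)^p=u^p.$$

In the rest of $\mathbb R^N_+$ we have $\sum_kF_k=qQ=u^p$. Thus

$$u(\bar x)=\int_{\mathbb R^N_+}G(\bar x,\bar y)\,u(\bar y)^p\,d\bar y .$$

The function $u$ is positive, since $G>0$ in the half-space and $F_n>0$ on $\mathcal N_n$.

Both $u$ and $\Gamma*(u^p1_{\mathbb R^N_+})$ are bounded on bounded sets. Split the source into its parts inside and outside a large ball. The inner part gives a $W^{2m,s}_{\rm loc}(\overline{\mathbb R^N_+})$ solution of the linear boundary value problem, for every $s<\infty$. In a smaller ball, the outer part gives a smooth solution of the homogeneous problem. Hence $u$ satisfies the boundary conditions and $(-\Delta)^mu=c_{m,N}u^p$ with $c_{m,N}>0$. Schauder theory [ADN] gives $u\in C^{2m}(\overline{\mathbb R^N_+})$. The function $c_{m,N}^{1/(p-1)}u$ solves (1.1), or its Navier version.

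It remains to check the three qualitative statements.

- On $\{\bar x_N\le1\}$, (4.6) gives $\operatorname{dist}(\bar x,\Sigma_n)\ge\theta_{n+1}$. Since $L_n^{-\lambda}\le\theta_n^{30\nu}$, (5.4) shows that $u$ is bounded there.
- We have $u(b_n)=L_n^\alpha f_n(0)^{1/p}\to\infty$, and the height of $b_n$ tends to $1$. So $u$ is unbounded on every wider strip.
- By (4.6), all the curves $\Sigma_n$ lie in $\{\bar y_N\le2+|\bar y|/2\}$. The distance to this set tends to infinity along every vertical ray. By (5.4), $u$ tends to $0$ along such a ray.

This completes the proof of Theorem 1.1. ∎
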